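\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}

\title{On the Exponent in the Eigenvalue Gap Problem for Integer Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
What is the smallest nonzero distance between two eigenvalues of an $n\times n$ integer matrix whose entries have absolute value at most $h$?

Abrams, Landau, Pommersheim and Srivastava found examples with gap $h^{-n^2/16+o(n^2)}$. We construct matrices with entries in $[0,h]$ and gap at most $h^{-3n^2/8+o(n^2)}$. The constant $3/8$ is optimal among matrices whose entries are polynomials in a large parameter. For arbitrary matrices and large $h$ it cannot be raised beyond $1/2$.

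We also show that the minimum gap is $(nh)^{-\Theta(n^2)}$ for every $h\ge 1$, and that this remains true for symmetric matrices and, when $h=1$, for graphs. As a by-product, the largest $k$ for which a plane curve of degree $d$ has an $A_k$ singularity is $\frac34d^2+O(d)$.
\end{abstract}

\section{Introduction}

This note concerns a question of Abrams, Landau, Pommersheim and Srivastava \cite{ALPS}:
\begin{quote}
What is the smallest nonzero distance between two eigenvalues of an $n\times n$ integer matrix of height at most $h$?
\end{quote}
Here the \emph{height} of a matrix or polynomial is the largest absolute value of an entry or coefficient. Following \cite{ALPS}, we call the answer $g(n,h)$.

When $n$ is large and $h$ is much larger, the bounds in \cite{ALPS} place the exponent $\log(1/g)/(n^2\log h)$ between $1/16$ and $1$. We narrow this range to $[3/8,1/2]$. Our main result is that
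\begin{equation}\label{eq:main}
g(n,h)\le h^{-3n^2/8+o(n^2)}
\end{equation}
as $n\to\infty$, uniformly in $h$. We expect $3/8$ to be the true exponent. We prove that no polynomial family of matrices does better, but we do not prove this for all integer matrices. We do determine the order of magnitude of $\log(1/g)$ for all $h$, with or without the requirement of symmetry.

\subsection{Background}

Before \cite{ALPS}, the smallest known gap was $2h^{-(n-2)}$, obtained by Parlett and Lu \cite{PL} from a symmetric tridiagonal matrix modeled on an example of Wilkinson. By realizing Mignotte's polynomials \cite{Mig} as factors of characteristic polynomials of Hessenberg matrices, the authors of \cite{ALPS} reached the gap $h^{-n^2/16+o(n^2)}$ with entries in $\{0,\dots,h\}$, and $2^{-n^2/64+o(n^2)}$ with entries in $\{0,1\}$. In the other direction, they deduced $g(n,h)\ge(2\sqrt n\,h)^{-n(n-1)}$ from Mahler's inequality \cite{Mah}. M\'erai and Shparlinski \cite{MS} sharpened the count of distinct eigenvalues in \cite{ALPS}, but we know of no later improvement to the bounds on $g$.

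Our examples, like those of \cite{ALPS}, have non-negative entries and real close eigenvalues, and for large $h$ these eigenvalues belong to a single irreducible factor.

\begin{theorem}\label{thm:main}
For every $0<\eps\le 1/20$ there are $n_0$ and $h_0$ with the following property. For all $n\ge n_0$ and all $h\ge2$, some $n\times n$ matrix with entries in $\{0,1,\dots,h\}$ has two distinct real eigenvalues at distance at most $h^{-(3/8-\eps)n^2}$. If $h\ge h_0$, the two eigenvalues are conjugate algebraic integers of degree at least $4n/5$.
\end{theorem}

The symmetric case was left open in \cite{ALPS}, where it is suggested that the gap might then stay near $h^{-n}$. It does not.

\begin{theorem}\label{thm:sym}
As $n\to\infty$, uniformly in $h\ge1$, there is a symmetric $n\times n$ matrix with entries in $\{0,1,\dots,h\}$ and two distinct eigenvalues at distance at most
\[
\max(n,h^4)^{-(1/32-o(1))n^2}.
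\]
In particular, the gap of a symmetric matrix can be as small as $h^{-n^2/8+o(n^2)}$. For $h=1$ the matrix is the adjacency matrix of a graph, and its gap is at most $n^{-n^2/32+o(n^2)}$.
\end{theorem}

The next theorem limits further progress. Part (a) is a routine discriminant estimate. Part (b) adapts an argument of Gusein-Zade and Nekhoroshev \cite{GN}.

\begin{theorem}\label{thm:lower}
\emph{(a)} For all $n\ge2$ and $h\ge1$ we have $g(n,h)\ge(\sqrt{5n}\,h)^{-n^2/2}$.

\emph{(b)} Let $P\in\C[x,t]$ be monic of degree $n$ in $x$, and suppose that its roots are $O(|t|^e)$ as $t\to\infty$, where $e$ is a positive integer. Then there is $c>0$ such that, for all large $|t|$, distinct roots of $P(\cdot,t)$ differ by at least $c\,|t|^{-3en^2/8}$.
\end{theorem}

Part (b) applies to the characteristic polynomial of any matrix whose entries are polynomials in $t$ of degree at most $e$. It also applies to the polynomials behind Theorem \ref{thm:main}, so its constant $3/8$ is sharp. Theorems \ref{thm:sym} and \ref{thm:lower}(a) together give
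\begin{equation}\label{eq:order}
\log\frac1{g(n,h)}=\Theta\bigl(n^2\log(nh)\bigr)
\end{equation}
for all large $n$ and all $h\ge1$, and the same for symmetric or normal matrices.

\subsection{Motivation}

The quantity $\log(1/g)$ is the number of bits of precision needed, in the worst case, to tell eigenvalues apart. It enters the running time of algorithms for the Jordan form \cite{DKRS}, and this was a motivation for \cite{ALPS}. By \eqref{eq:order}, the standard estimate $O(n^2\log(nh))$ for this number cannot be improved for any $h$, even for symmetric input.

The gap problem is also related to two older problems. The first asks for the largest $k=k(d)$ such that a complex plane curve of degree $d$ has a singular point of type $A_k$, that is, with local equation $y^2=x^{k+1}$. Gusein-Zade and Nekhoroshev \cite{GN} proved $k(d)\le\frac34d^2+O(d)$. The best lower bound has been Orevkov's $\frac7{12}d^2-O(d)$ \cite{Ore}; see \cite[Remark 5]{Kol} for a recent account.

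The second asks how close the roots of an integer polynomial of degree $d$ and large height $H$ can be. Mahler's lower bound has order $H^{-(d-1)}$, and Bugeaud and Dujella \cite{BD} gave examples with gap of order $H^{-(2d-1)/3}$. Our construction settles the first problem asymptotically and improves the second for large $d$.

\begin{corollary}\label{cor:other}
\emph{(a)} We have $k(d)=\frac34d^2+O(d)$.

\emph{(b)} For each $d\ge10$ there are integer polynomials of degree at most $d$ and arbitrarily large height $H$ having two distinct real roots at distance $O_d(H^{-(3d/4-6)})$.
\end{corollary}

\subsection{Approach}

The proof of Theorem \ref{thm:main} has an algebraic half and an arithmetic half.

The algebraic half starts from the conic $(\xi_1+\xi_2+\xi_3)^2=4(\xi_1\xi_2+\xi_1\xi_3+\xi_2\xi_3)$, which is tangent to the three coordinate lines. Persson \cite{Per} substituted $N$th powers of the coordinates for the $\xi_i$. The resulting curve has degree $2N$ and $3N$ singular points of type $A_{N-1}$. This is asymptotically the right total amount of singularity, but it is spread over many points. We substitute instead modified $N$th powers of the three \emph{roots of a cubic}, and this collects it at one point. To pass to one variable, we use a polynomial with a tiny root together with a high power of $x$, as Mignotte did. Similar substitutions appear in \cite{GN,Ore}.

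The arithmetic half realizes the resulting polynomial, of degree $n$, by a matrix of the same size and of small height. As in \cite{ALPS}, the entries of a Hessenberg matrix serve as digits. The matrices there have zero diagonal and keep their digits in one quarter of the entries. Ours have a large, slowly increasing diagonal, which makes nearly the whole upper triangle available. We find the digits by carrying, and each carry is a conjugation. This can be viewed as an integer counterpart of the $n\times n$ determinantal representations of plane curves (see \cite{Ple}).

The proof of Theorem \ref{thm:sym} is independent of these ideas. It attaches a long path to the \emph{inverse} of an ill-conditioned matrix.

\section{A Polynomial with Two Close Branches}\label{sec:F}

Fix an even integer $N\ge4$. Let $V_1,V_2,V_3$ be the roots of the cubic equation
\begin{equation}\label{eq:cubic}
V(V-u)(V-v)=w,
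\end{equation}
put $\xi_i=V_i^N(V_i-v)$, and define
\begin{equation}\label{eq:F}
\begin{aligned}
F(u,v,w)&=(\xi_1+\xi_2+\xi_3)^2-4(\xi_1\xi_2+\xi_1\xi_3+\xi_2\xi_3)\\
&=(\xi_3-\xi_1-\xi_2)^2-4\xi_1\xi_2 .
\end{aligned}
\end{equation}
The first expression is symmetric in the $V_i$, so $F\in\Z[u,v,w]$. If $u,v,w$ are given weights $1,1,3$, then $F$ is homogeneous of degree $2N+2$. For instance, $N=4$ gives
\[
F(u,1,w)=u^8(1-u)^2+2u^4(1-4u^2+5u^3)w+(1+2u-5u^2-2u^3+25u^4)w^2+(8+20u)w^3 .
\]

\begin{lemma}\label{lem:lead}
As a polynomial in $v$, $F$ has leading term $w^2v^{2N-4}$.
\end{lemma}

\begin{proof}
Fix $u,w$ and let $v\to\infty$. Two roots of \eqref{eq:cubic}, say $V_1$ and $V_2$, tend to $0$ and $u$, and then $V_3=v+O(1)$. Thus $\xi_1,\xi_2=O(v)$, while \eqref{eq:cubic} gives
\[
\xi_3=\frac{wV_3^{N-1}}{V_3-u}=wv^{N-2}+O(v^{N-3}).
\]
Since $N\ge4$, it follows that $F=w^2v^{2N-4}+O(v^{2N-5})$.
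\end{proof}

The point of the construction is the next lemma. Although $F$ has degree only about $2N$, it has two branches that agree to order $N^2/2$.

\begin{lemma}\label{lem:branches}
Near $(u,w)=(0,0)$, the polynomial $F(u,1,w)$ is a nonvanishing holomorphic function times $(w-\psi_+(u))(w-\psi_-(u))$. Here $\psi_\pm$ are convergent power series with real coefficients, and
\[
\psi_\pm(u)=-u^N\bigl(1+O(u)\bigr),\qquad
\psi_+(u)-\psi_-(u)=4(-1)^{N/2}u^{N^2/2}\bigl(1+O(u)\bigr).
\]
\end{lemma}

\begin{proof}
Set $v=1$. At $u=w=0$ the roots of \eqref{eq:cubic} are $0,0,1$. Let $V_3$ be the root near $1$. It is simple, so $V_3$ and all symmetric polynomials in $V_1,V_2$ are holomorphic in $(u,w)$, with real Taylor coefficients. In particular this holds for $W=\xi_3-\xi_1-\xi_2$. Since $V_1V_2V_3=w$, we have
\[
\xi_1\xi_2=w^N\,V_3^{-N}(1-V_1)(1-V_2)=w^NU^2,
\]
where $U$ is holomorphic with real coefficients and $U(0,0)=1$. By \eqref{eq:F},
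\[
F(u,1,w)=F_+F_-,\qquad F_\pm=W\mp2w^{N/2}U .
\]

When $w=0$ the roots are $0,u,1$, so $W(u,0)=u^N(1-u)$. When $u=0$ we have $\xi_3=wV_3^{N-2}=w+O(w^2)$. We also have $V_1,V_2=O(|w|^{1/2})$, and hence $\xi_1,\xi_2=O(w^2)$. So $\partial_wW(0,0)=1$, and
\[
F_\pm(u,w)=u^N(1-u)+w\bigl(1+O(|u|+|w|)\bigr).
\]
By the implicit function theorem, $F_\pm$ is a nonvanishing function times $w-\psi_\pm(u)$, where $\psi_\pm$ has real coefficients and equals $-u^N(1+O(u))$. Finally,
\[
W(u,\psi_+)-W(u,\psi_-)=2\psi_+^{N/2}U(u,\psi_+)+2\psi_-^{N/2}U(u,\psi_-)=4(-u^N)^{N/2}\bigl(1+O(u)\bigr),
\]
and the left side is $(\psi_+-\psi_-)(1+O(u))$.
\end{proof}

\section{From Polynomials to Matrices}\label{sec:carry}

We now show that a large class of polynomials of degree $n$ occur as characteristic polynomials of $n\times n$ matrices of small height.

\begin{lemma}\label{lem:carry}
Let $r\ge1$, $m\ge2$ and $t\ge8$ be integers. Let $d_1\le\dots\le d_n$ belong to $\{0,t,2t,\dots,rt\}$, with no value occurring more than $m$ times. Suppose that $R\in\Z[x]$ has degree less than $n$ and
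\begin{equation}\label{eq:R}
|R(x)|\le\frac{(t/4)^{n-m}}{3r}\qquad\text{on the circle }|x|=2rt .
\end{equation}
Then $P=\prod_{i=1}^n(x-d_i)+R$ is the characteristic polynomial of an integer matrix of height at most $rt$.
\end{lemma}

\begin{proof}
Let $J$ be the matrix with diagonal $d_1,\dots,d_n$, ones immediately below the diagonal, and zeros elsewhere. Put $\lambda=t/4$, and for an upper triangular matrix $A$ define
\[
\|A\|=\sum_{i\le j}|A_{ij}|\,\lambda^{i-j}.
\]
This norm is submultiplicative. Call an upper triangular integer matrix $A$ \emph{admissible} if $J+A$ has characteristic polynomial $P$ and $\|A\|<\lambda^{1-m}$.

\paragraph{A starting point.}
Let $\pi_i=\prod_{l\le i}(x-d_l)$, and write $R=\sum_{i=1}^nc_i\pi_{i-1}$ with $c_i\in\Z$. In the basis $\pi_0,\dots,\pi_{n-1}$ of $\Z[x]/(P)$, multiplication by $x$ has matrix $J+A$, where $A_{in}=-c_i$ and the other entries of $A$ vanish. So $J+A$ has characteristic polynomial $P$.

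The coefficient $c_i$ is the integral of $R/\pi_i$ around $|x|=2rt$, divided by $2\pi\sqrt{-1}$. On this circle $|\pi_i|\ge t^i$, so \eqref{eq:R} gives $|c_i|\le\frac23\,t^{1-i}\lambda^{n-m}$. Hence
\[
\|A\|=\sum_{i=1}^n|c_i|\lambda^{i-n}\le\frac23\,t\lambda^{-m}\sum_{i\ge1}4^{-i}=\frac89\lambda^{1-m},
\]
and $A$ is admissible.

\paragraph{Carrying.}
There are finitely many admissible matrices. Let $A$ now be one of least norm, and suppose that $A_{ij}\ne0$. Then $\lambda^{i-j}\le\|A\|<\lambda^{1-m}$, so $j-i\ge m$. Therefore $d_j-d_i\ge t=4\lambda$. We claim that $|A_{ij}|<d_j-d_i$.

Suppose not. Let $E=E_{ij}$ be the matrix unit, and let $\sigma=\pm1$ have the sign opposite to $A_{ij}$. Since $j-i\ge2$, we have $E(J+A)E=0$. Thus $(I+\sigma E)(J+A)(I+\sigma E)^{-1}=J+A'$, where
\[
A'=A+\sigma(d_j-d_i)E+\sigma\bigl(E_{i,j-1}-E_{i+1,j}+EA-AE\bigr)
\]
is again an upper triangular integer matrix. Adding $\sigma(d_j-d_i)E$ to $A$ lowers the norm by exactly $(d_j-d_i)\lambda^{i-j}\ge4\lambda\cdot\lambda^{i-j}$. The last term has norm at most $(2\lambda+2\|A\|)\lambda^{i-j}$, which is smaller because $\|A\|<1<\lambda$. So $A'$ is admissible and $\|A'\|<\|A\|$, a contradiction.

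We conclude that $A$ has zero diagonal and height less than $rt$. Hence $J+A$ has height at most $rt$.
\end{proof}

Negative entries can be removed at almost no cost.

\begin{lemma}\label{lem:nonneg}
Let $M$ be an $n\times n$ integer matrix of height at most $H$, and let $N\ge1$. There is a square matrix of size $n+\lceil n/N\rceil$, with entries in $\{0,1,\dots,2NH\}$, whose eigenvalues include those of $M$.
\end{lemma}

\begin{proof}
Partition the indices into $\lceil n/N\rceil$ groups of size at most $N$, and let $G$ be the $0$-$1$ matrix whose rows indicate the groups. If $Mz=\theta z$, then $(z,-Gz)$ is an eigenvector with eigenvalue $\theta$ of
\[
\begin{pmatrix}M&0\\-GM&0\end{pmatrix},
\]
a matrix of height at most $NH$. The coordinates of $(z,-Gz)$ sum to zero. It therefore remains an eigenvector, with the same eigenvalue, when $NH$ is added to every entry of the matrix.
\end{proof}

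\begin{remark}
Lemma \ref{lem:carry} also bears on a counting question in \cite{ALPS}. Fix $r$, and take $m=\lceil n/r\rceil$ and $t=\lfloor h/r\rfloor$. Condition \eqref{eq:R} holds whenever the coefficient of $x^j$ in $R$ has absolute value at most $(t/4)^{n-m}/(3rn(2rt)^j)$ for every $j$. This allows at least $t^{(n-m)^2/2}C^{-n^2}$ choices of $R$, with $C$ depending only on $r$. Since $r$ is arbitrary, the matrices of height at most $h$ have at least $h^{(1/2-o(1))n^2}$ distinct characteristic polynomials as $n,h\to\infty$. The matrices of \cite{ALPS,MS} give the constant $1/4$. Hadamard's inequality shows that $1/2$ is optimal when $\log h/\log n\to\infty$.
\end{remark}

\section{Matrices with gap $h^{-3n^2/8+o(n^2)}$}\label{sec:main}

Fix an even $N\ge4$ and put $r=16N^2$. Given integers $m\ge4N$ and $t\ge8$, let $k=2Nm$. Choose monic polynomials $v(x)$ of degree $k+2m$ and $q(x)$ of degree $3k-1$, each having all its roots in $\{t,2t,\dots,rt\}$, spread as evenly as possible over these $r$ values. With $F$ as in Section \ref{sec:F}, define
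\[
u(x)=x^k,\qquad w(x)=xq(x)-1,\qquad P(x)=F\bigl(u(x),v(x),w(x)\bigr).
\]
We also put
\[
n'=6k+(2N-4)(k+2m)=4(N^2+2N-2)\,m,\qquad c_N=\frac{6N^4-N^3}{16(N^2+2N-2)^2}.
\]
Note that $c_N\to3/8$ as $N\to\infty$.

\begin{proposition}\label{prop:P}
There is $t_0$, depending only on $N$, such that the following hold for all $t\ge t_0$ and $m\ge4N$.
\begin{enumerate}
\item[\emph{(i)}] $P$ is the characteristic polynomial of an $n'\times n'$ integer matrix of height at most $rt$, and all its roots have modulus less than $2rt$.
\item[\emph{(ii)}] $P$ has two distinct real roots at distance at most $t^{-c_Nn'^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\Pi=(xq)^2v^{2N-4}$, a monic polynomial of degree $n'$. It has a double root at $0$. Each of $t,\dots,rt$ is a root of multiplicity at most
\[
2\Bigl\lceil\frac{\deg q}r\Bigr\rceil+(2N-4)\Bigl\lceil\frac{\deg v}r\Bigr\rceil\le\frac{n'}r+2N\le m .
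\]
By Lemma \ref{lem:lead}, $R=P-\Pi$ is the sum of $(1-2xq)v^{2N-4}$ and a fixed integer combination of products $u^av^bw^c$ with $a+b+3c=2N+2$ and $b\le2N-5$. The first term has degree $n'-3k$, and $u^av^bw^c$ has degree $(2N+2)k+2mb$. All these degrees are at most $n'-2m$.

On the circle $|x|=2rt$, each of $u,v,w,xq$ is bounded by $4rt$ raised to its degree. Hence $|R|\le C(4rt)^{n'-2m}$ there, where $C\ge1$ depends only on $N$. So \eqref{eq:R} holds, with $n'$ in place of $n$, as soon as
\[
t^m\ge3rC\,(16r)^{n'} .
\]
The ratio $n'/m$ depends only on $N$, so this is true once $t$ is large in terms of $N$. Lemma \ref{lem:carry} now provides the matrix. On the same circle $|\Pi|\ge t^{n'}>|R|$, so the bound on the roots follows from Rouch\'e's theorem.

(ii) Substitute $x=y/q(0)$ with $|y|\le3$. In this part, $o(1)$ refers to $t\to\infty$ and is uniform in $m$ and $y$. Since $|q(0)|\ge t^{3k-1}$, we have $|x|\le3t^{1-3k}$. It follows that
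\[
q(x)/q(0)=1+o(1),\qquad w=y-1+o(1),\qquad u=o(1),\qquad |v|\ge1 .
\]
Using the series of Lemma \ref{lem:branches}, define
\[
\Theta_\pm(y)=w-v^3\psi_\pm(u/v).
\]
These functions are holomorphic for $|y|\le3$ and real for real $y$. Their zeros give roots of $P$, because $P=v^{2N+2}F(u/v,1,w/v^3)$.

We have $|v^3\psi_\pm(u/v)|\le2|u|^N$, so $\Theta_\pm(y)=y-1+o(1)$. For large $t$, each $\Theta_\pm$ therefore has a zero $y_\pm\in(0,2)$, and Cauchy's estimate gives $\Theta_\pm'\ge1/2$ on $[0,2]$. At the point $y=y_-$ we have
\[
\Theta_+(y_-)=v^3\bigl(\psi_-(u/v)-\psi_+(u/v)\bigr)\qquad\text{and}\qquad0<|u|\le(2t^{1-3k})^k\le t^{-k(3k-2)} .
\]
By Lemma \ref{lem:branches}, $\Theta_+(y_-)$ is nonzero and has absolute value at most $5|u|^{N^2/2}$. The mean value theorem now gives $0<|y_+-y_-|\le10\,|u|^{N^2/2}$. Since $|q(0)|\ge10$, the two roots $y_\pm/q(0)$ of $P$ differ by at most $t^{-k(3k-2)N^2/2}$. Finally,
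\[
k(3k-2)N^2/2=N^3m(6Nm-2)\ge(6N^4-N^3)m^2=c_Nn'^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $N$ so large that $c_NN^2/(N+1)^2>3/8-\eps$. Given $n$ and $h$, put $t=\lfloor h/(2Nr)\rfloor$, and take the largest $m$ for which $n'+\lceil n'/N\rceil\le n$. For large $n$ and $h$, Proposition \ref{prop:P} applies. Apply Lemma \ref{lem:nonneg} to the matrix it provides, and pad the result with zero rows and columns. This gives an $n\times n$ matrix with entries in $\{0,\dots,h\}$ and two real eigenvalues at a distance $\delta$, where $0<\delta\le t^{-c_Nn'^2}$.

We have $n'/n\to N/(N+1)$ as $n\to\infty$, and $\log t/\log h\to1$ as $h\to\infty$. So there are $n_0$ and $h_0$ such that $\delta\le h^{-(3/8-\eps)n^2}$ whenever $n\ge n_0$ and $h\ge h_0$.

Any two roots of $P$ differ by at most $4rt\le h$. If our two eigenvalues had different minimal polynomials, the resultant of these polynomials would be a nonzero integer of absolute value at most $\delta h^{n^2/4}<1$. So they have the same minimal polynomial, of degree $d$ say. Its discriminant gives $1\le\delta h^{d^2/2}$. Hence $d^2\ge(3/4-2\eps)n^2$, and $d\ge4n/5$.

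For $h<h_0$ we use the graphs of Theorem \ref{thm:sym}, whose proof below does not depend on this section. After $n_0$ is increased, their gap $n^{-n^2/32+o(n^2)}$ is less than $h_0^{-n^2}$.
\end{proof}

\section{Symmetric matrices and graphs}\label{sec:sym}

The next lemma turns one tiny eigenvalue into two extremely close ones. It rests on the known fact that the inverse of a path is, up to signs, a half graph (cf.\ \cite{God}).

\begin{lemma}\label{lem:tail}
Let $B$ be an invertible symmetric $k\times k$ matrix with entries in $\{0,\dots,h\}$, and suppose that the spectral radius $\Lambda$ of $B^{-1}$ exceeds $2$. For every $m\ge1$ there is a symmetric matrix of size $2k+4m+2$, with entries in $\{0,\dots,h\}$, that has two distinct eigenvalues at distance at most $(\Lambda-1)^{-4m}$. If $B$ is the adjacency matrix of a graph, so is this matrix.
\end{lemma}

\begin{proof}
Let $K=\pm B^{-1}$, with the sign chosen so that $\Lambda$ is an eigenvalue of $K$. Choose an index $p_0$ at which some corresponding eigenvector is nonzero. Viewing $K$ as a weighted graph, form $K_L$ by attaching at $p_0$ a path with $L$ new vertices and edges of weight $1$. Let $\mu_L$ be the largest eigenvalue of $K_L$, so that $\mu_0=\Lambda$.

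\paragraph{The $\mu_L$ are distinct.}
By interlacing, $\mu_L\le\mu_{L+1}$. Suppose that equality holds. Then every top eigenvector of $K_L$, extended by zero, maximizes the Rayleigh quotient of $K_{L+1}$ and so is an eigenvector of $K_{L+1}$. The eigenvalue equations along the path force it to vanish on the whole path, including $p_0$. For $L=0$ this contradicts the choice of $p_0$, so $\mu_1>\Lambda$. For $L\ge1$ it makes $\mu_L\ge\mu_1>\Lambda$ an eigenvalue of $K$, which is also impossible.

\paragraph{The $\mu_L$ are close.}
Let $z$ be an eigenvector of $K_{L+2}$ for $\mu=\mu_{L+2}$. Let $z_0,\dots,z_{L+2}$ be its values along the path, starting at $p_0$, and put $z_{L+3}=0$. For $1\le j\le L+2$ we have $\mu z_j=z_{j-1}+z_{j+1}$, and downward induction gives $|z_{j-1}|\ge(\Lambda-1)|z_j|$. The restriction $z'$ of $z$ to the vertices of $K_L$ is therefore nonzero, and
\[
z'^{\,T}K_Lz'=\mu|z'|^2-z_Lz_{L+1}\ge\bigl(\mu-(\Lambda-1)^{-2L}\bigr)|z'|^2 .
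\]
Altogether,
\begin{equation}\label{eq:mu}
0<\mu_{L+2}-\mu_L\le(\Lambda-1)^{-2L}.
\end{equation}

\paragraph{Inverting.}
Build a symmetric matrix $B_m$ from $B$ in two steps. First repeat the row and column $p_0$ another $m$ times, calling the new indices $p_1,\dots,p_m$. Then add indices $q_1,\dots,q_m$, with entry $1$ between $q_j$ and $p_i$ whenever $1\le j\le i\le m$, and all other new entries zero. The entries of $B_m$ lie in $\{0,\dots,h\}$, and $B_m$ is the adjacency matrix of a graph if $B$ is.

Let $y=B_mz$. Write $y^\circ,z^\circ$ for the restrictions to the original indices, and $e$ for the coordinate vector at $p_0$. Then
\[
y^\circ=B\Bigl(z^\circ+e\sum_{i=1}^mz_{p_i}\Bigr),\qquad
y_{p_i}=y_{p_0}+\sum_{j=1}^iz_{q_j},\qquad
y_{q_j}=\sum_{i=j}^mz_{p_i}.
\]
With the convention $y_{q_{m+1}}=0$, the solution is
\[
z^\circ=B^{-1}y^\circ-y_{q_1}e,\qquad z_{q_j}=y_{p_j}-y_{p_{j-1}},\qquad z_{p_j}=y_{q_j}-y_{q_{j+1}} .
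\]
So $B_m^{-1}$ consists of $B^{-1}$ and the path $p_0,q_1,p_1,\dots,q_m,p_m$, with edge weights $\pm1$. Conjugating by a diagonal sign matrix turns it into $\pm K_{2m}$, with the sign chosen at the start. Hence $B_m\oplus B_{m+1}$ has the eigenvalues $\pm1/\mu_{2m}$ and $\pm1/\mu_{2m+2}$, both with that sign. Since $\mu_L>1$, the lemma follows from \eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
We apply Lemma \ref{lem:tail} with $k=2\lfloor n/8\rfloor$ and $m=\lfloor n/8\rfloor-1$, and pad with zeros to reach size $n$. Note that $4m=(1/2-o(1))n$.

Suppose first that $h^4\le n$. Alon and Vu \cite{AV} proved that there are invertible $\ell\times\ell$ matrices $X$ with entries in $\{0,1\}$ whose inverses have an entry of absolute value $\ell^{(1/2+o(1))\ell}$. Take $\ell=k/2$ and
\[
B=\begin{pmatrix}0&X\\X^T&0\end{pmatrix}.
\]
This is the adjacency matrix of a graph, and $\Lambda\ge n^{(1/16-o(1))n}$. The gap is at most $n^{-(1/32-o(1))n^2}$.

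Suppose next that $h^4>n$. Let $b=\lfloor\sqrt{h-1}\rfloor$, so that $b^2\ge h/4$. Let $X$ be the $k\times k$ matrix with ones on the diagonal, $b$ immediately below it, and zeros elsewhere. Then $B=XX^T$ has entries in $\{0,\dots,h\}$. The corner entry of $X^{-1}$ is $\pm b^{k-1}$, so $\Lambda\ge(h/4)^{k-1}=h^{(1/4-o(1))n}$. The gap is at most $h^{-(1/8-o(1))n^2}$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
Let $\theta_1,\dots,\theta_d$ be the distinct eigenvalues, and let $\delta=|\theta_1-\theta_2|$ be the smallest gap. The $\theta_i$ are the roots of a monic squarefree integer polynomial, so $\prod_{i<j}|\theta_i-\theta_j|^2\ge1$. If $d=2$ we are done, so let $d\ge3$. Schur's inequality $\sum|\theta_i|^2\le n^2h^2$ gives $\sum_{i<j}|\theta_i-\theta_j|^2\le dn^2h^2$. The number of pairs other than $(1,2)$ lies between $d^2/5$ and $d^2/2$. Applying the inequality of arithmetic and geometric means to these pairs, we get
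\[
\delta^{-2}\le(5n^2h^2/d)^{d^2/2}\le(5nh^2)^{n^2/2},
\]
since the middle expression increases with $d$ for $d\le n$.
\end{proof}

For part (b) we need three standard facts about isolated singularities of surfaces in $\C^3$. The first two can be found in \cite{AGV}, and the third is a case of Steenbrink's theorem \cite{Ste}. They are combined here as in \cite[Statement 1]{GN}.
\begin{enumerate}
\item[(S1)] If an isolated singularity deforms to one of type $A_\ell$, then the intersection form on the second homology of its Milnor fiber is negative definite on a sublattice of rank $\ell$. Any smooth surface obtained by a sufficiently small perturbation of the equation contains a copy of this Milnor fiber.
\item[(S2)] Suppose that a smooth affine surface has an equation whose leading part, for some positive weights, has an isolated singularity. Then the surface is diffeomorphic to the Milnor fiber of that leading part, and this fiber depends only on the weights and the degree.
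\item[(S3)] For the Milnor fiber of $z^2=y^a+s^b$, the negative index of the intersection form is the number of integer pairs with $0<i<a$, $0<j<b$ and $1/2<i/a+j/b<3/2$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Passing to the squarefree part of $P$ can only lower $n$, so assume that $P$ is squarefree. Replacing $t$ by a power of $t$ multiplies $e$ by the same exponent and does not change the assertion. By Puiseux's theorem we may therefore assume that the roots are $s^{-e}y_i(s)$, where $s=1/t$ and $y_1,\dots,y_n$ are distinct functions holomorphic at $s=0$.

The coefficient of $x^{n-j}$ in $P$ has degree at most $ej$ in $t$. Consequently
\[
G(y,s)=\prod_{i=1}^n\bigl(y-y_i(s)\bigr)=s^{en}P(s^{-e}y,s^{-1})
\]
is a polynomial, of weighted degree at most $en$ when $y$ and $s$ have weights $e$ and $1$.

Suppose that $y_1-y_2$ vanishes to order $\nu\ge1$ at $s=0$. The surface $z^2=G$ has an isolated singularity at $(y,s,z)=(y_1(0),0,0)$. Adding a small constant to each of $y_3,\dots,y_n$ deforms it to a singularity of type $A_{2\nu-1}$. Let $G'$ be a small generic perturbation of $G$ among polynomials of weighted degree at most $en$. By (S1), the smooth surface $z^2=G'$ has negative index at least $2\nu-1$. By (S2), its negative index is given by (S3) with $a=n$ and $b=en$.

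For each $i$, the number of values of $j$ counted in (S3) is at most $en\,\phi(i/n)$, where $\phi(\tau)=1-|\tau-1/2|$. Since $\phi$ is concave and positive on $[0,1]$, the trapezoid rule gives
\[
2\nu-1\le en\sum_{i=1}^{n-1}\phi(i/n)\le en^2\int_0^1\phi=\frac34en^2 .
\]
The distance between the two roots has order $|t|^{e-\nu}$, and $\nu-e\le3en^2/8$. The same inequality is trivial when $\nu=0$. This applies to every pair of roots.
\end{proof}

\section{Plane curves and root separation}

Both parts of Corollary \ref{cor:other} follow from Lemma \ref{lem:branches} by a substitution. Given $d\ge10$, let $N$ be the largest even integer with $2N+2\le d$.

\begin{proof}[Proof of Corollary \ref{cor:other}(a)]
The curve $F(y,1,y-x^3)=0$ has degree at most $2N+2$. Near the origin it consists of the two branches $y-\psi_\pm(y)=x^3$. These are the graphs $y=\eta_\pm(x^3)$, where $\eta_\pm$ is the local inverse of $y\mapsto y-\psi_\pm(y)$. Like $\psi_+-\psi_-$, the difference $\eta_+-\eta_-$ vanishes to order exactly $N^2/2$. So the branches are smooth and meet with multiplicity $3N^2/2$, which means that the origin has type $A_{3N^2-1}$. Adding lines that miss the origin brings the degree up to $d$. Thus $k(d)\ge3N^2-1=\frac34d^2-O(d)$. The matching upper bound is
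\[
k(d)\le(d-1)^2-\lfloor d/2\rfloor\bigl(\lfloor d/2\rfloor-1\bigr),
\]
proved in \cite[Statement 1]{GN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:other}(b)]
For a large integer $a$, substitute
\[
u=ax-1,\qquad v=a,\qquad w=a^2(ax-1)+x^3
\]
into $F$. The result has degree at most $2N+2$ and height $O_d(a^{2N+2})$. Put $x=a^{-1}+a^{-6}y$ with $|y|\le3$, so that $u/v=a^{-6}y$. The equations $w/v^3=\psi_\pm(u/v)$ become
\[
y+(1+a^{-5}y)^3-a^6\psi_\pm(a^{-6}y)=0 .
\]
The left sides tend to $y+1$ uniformly as $a\to\infty$. Near $y=-1$ their difference is nonzero and is $O(a^{6-3N^2})$. As in Proposition \ref{prop:P}(ii), we obtain two distinct real roots $x$ at distance $O_d(a^{-3N^2})$. This distance tends to zero, so the heights are unbounded. Finally, $2N+2\ge d-3$ gives
\[
\frac{3N^2}{2N+2}>\frac34(2N+2)-3>\frac34d-6 .\qedhere
\]
\end{proof}

\section{Questions}

The main question left open is whether \eqref{eq:main} is sharp when $h$ is large compared with $n$. Theorem \ref{thm:lower}(b) says that it is sharp for polynomial families, but the proof is topological and says nothing about individual integer matrices. Passing from families to integers may be very hard. Already for monic cubics, the best polynomial families for root separation are known to be optimal only under Hall's conjecture \cite{BM}.

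\begin{enumerate}
\item Does $\log(1/g(n,h))/(n^2\log h)$ tend to $3/8$ when $n\to\infty$ and $\log h/\log n\to\infty$? Can the upper bound $1/2$ be lowered at all?
\item What is the corresponding constant for symmetric matrices? Our results place it between $1/8$ and $1/2$.
\item For fixed $h$, does $\log(1/g(n,h))/(n^2\log n)$ converge? Its limit points lie between $1/32$ and $1/4$.
\end{enumerate}

\end{document}
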